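\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\la}{\mathrm{la}}
\DeclareMathOperator{\gr}{gr}
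\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{\textsc{Completed homology of Shimura varieties\\ and the Sarnak--Xue bound}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an unramified prime larger than the Coxeter number. We bound the dimension of the $p$-adic completed homology of a Shimura variety below the middle degree by an explicit Lie-theoretic quantity. For congruence quotients of the complex ball, this proves the Sarnak--Xue conjecture for cohomological representations along $p$-power towers, with a smaller exponent than the conjectured one.
\end{abstract}

\textbf{Key words}: Shimura varieties, completed homology, growth of Betti numbers, crossed products, $\mathcal{D}$-modules, nilpotent orbits.

\tableofcontents

\section{Introduction}

Let $G$ be a simply connected, almost simple group over $\Q$ whose symmetric space $X$ is Hermitian of complex dimension $d\geq 1$. Let $\Gamma\subset G(\Q)$ be a congruence subgroup. Along the principal congruence subgroups $\Gamma(q)$, the $d$-th Betti number grows like the index and the lower ones grow more slowly. Sarnak and Xue \cite{SX} proposed a quantitative form of this. They conjectured that an irreducible unitary representation $\pi$ of $G(\R)$ occurs at level $q$ with multiplicity
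$$m(\pi,\Gamma(q))\ll_\varepsilon[\Gamma:\Gamma(q)]^{2/r(\pi)+\varepsilon},$$
where $r(\pi)$ is the infimum of those $r\geq2$ for which the matrix coefficients of $\pi$ lie in $L^r$. When $X$ is the complex ball, the cohomological case of the conjecture predicts the exponent $i/d$ for the $i$-th Betti number, $i<d$.

\vskip5pt
The strongest results in this direction are automorphic. For $d=2$ and $i=1$, Marshall \cite{Ma} found the sharp exponent $3/8$. Marshall--Shin \cite{MS} obtained the exponent $\frac{(d+1)i}{d(d+2)}$, which they expect to be sharp, for unitary groups of Hermitian forms and levels composed of split primes. Other unitary groups are treated in \cite{GG,DG}, and classes coming from theta lifts in \cite{CMa}. These works rely on the endoscopic classification or on the theta correspondence.

\vskip5pt
For levels $q=p^n$, Calegari--Emerton \cite{CE09,CE12} introduced a $p$-adic approach. The completed homology $\tH_i=\Q_p\otimes\varprojlim_nH_i(\Gamma(p^n),\Z_p)$ is a finitely generated module over an Iwasawa algebra, and its dimension controls the growth of Betti numbers. The vanishing theorems of Scholze \cite{Sch}, Hansen--Johansson \cite{HJ} and Rodr\'iguez Camargo \cite{RC} give
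$$\dim\tH_i\leq\dim G-(d-i).$$
For Hilbert modular varieties, Pan \cite{Pan} recently improved the saving to $3(d-i)$, using his work with Lan \cite{LP}. These bounds are far from the Sarnak--Xue prediction. For Picard modular surfaces, the general one gives $\dim\tH_1\leq7$, where $4$ would be needed.

\vskip5pt
In this article we show that the $p$-adic approach does reach the Sarnak--Xue bound for the ball, and that it gives an explicit exponent for every $G$. One step of our argument resembles the method by which Schmidt--Vu \cite{SV} estimate the dimension of equivariant $\cD$-modules. They pass to a Banach algebra which is a crossed product of a finite group over a completed enveloping algebra. Restriction to the latter does not change the dimension, so that an estimate with no group in it can be applied. We make a similar restriction, but we keep track of the characteristic variety and not only of its dimension.

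\vskip5pt
Section \ref{sec_reminder} collects background material, and section \ref{sec_local} contains the local theory. At certain critical radii, restriction along the crossed product moves a point $\xi$ of the characteristic variety along the line $\xi+u\varphi(\xi)$, where $\varphi$ is the Frobenius. If an ideal of the enveloping algebra annihilates the module, its associated variety must contain the whole line. The idea of extracting several equations from one symbol at radii near $1$ is due to Sorgdrager \cite{So}, who applied it to the Casimir elements of $\mathrm{GL}_2$.

\vskip5pt
Section \ref{sec_global} supplies the ideal. Let $\cP$ be the flag variety attached to the Hodge cocharacter, which has dimension $d$. Let $\Sigma_i$ be the set of elements of the Lie algebra whose zero locus, on $\cP$ and on each of its Galois conjugates, has dimension at least $d-i$. Our first result holds for all primes, cf. \ref{thm_ann}.

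\vskip5pt
\textbf{Theorem 1.} {\it For $i<d$, the locally analytic vectors in the $i$-th completed cohomology are annihilated by an ideal of the enveloping algebra whose associated variety lies in $\Sigma_i$.}

\vskip5pt
The proof rests on the Kodaira vanishing theorem of Lan--Pan. Pan \cite{Pan} proved a finer statement for Hilbert modular varieties by translation functors, and pointed out that the method should extend to other groups.

\vskip5pt
In section \ref{sec_dim} we bound the dimension of a variety all of whose lines $\xi+u\varphi(\xi)$ lie in $\Sigma_i$. The main step is an isotropy argument, modelled on the theorem of Laumon \cite{La} and Ginzburg \cite{Gi} that the global nilpotent cone is Lagrangian. Nilpotent pencils in characteristic zero were studied in \cite{CMo}. Call $p$ \emph{suitable} if $G$ is unramified at $p$ and $p$ exceeds the Coxeter number $h$. For $\zeta$ in the Lie algebra over $\overline{\F}_p$, we put
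$$\delta(\zeta)=\tfrac12\dim(G\cdot\zeta)+e(\zeta),$$
where $e(\zeta)$ is a sum of degrees of invariant polynomials, see \ref{def_delta}. Let $\delta_i$ be the maximum of $\delta$ on $\Sigma_i$. We obtain our second result, cf. \ref{thm_dim} and \ref{thm_growth}.

\vskip5pt
\textbf{Theorem 2.} {\it Let $p$ be suitable and $i<d$. Then $\dim\tH_i\leq\delta_i$. For every algebraic representation $V$ of $G$, one has $\dim H^i(\Gamma(p^n),V)\ll p^{n\delta_i}$.}

\vskip5pt
Section \ref{sec_examples} evaluates this bound. Let $f$ be the number of simple factors of $G_{\mathbb C}$. Our main application is the following, cf. \ref{thm_ball} and \ref{cor_SX}.

\vskip5pt
\textbf{Theorem 3.} {\it Let $G(\R)$ be the product of $\mathrm{SU}(d,1)$ and a compact group, and let $p>d+1$ be unramified for $G$. For $i<d$ one has $\dim\tH_i\leq f(d+1)i$ and
$$\dim H^i(\Gamma(p^n),V)\ll[\Gamma:\Gamma(p^n)]^{\frac{(d+1)i}{d(d+2)}}.$$
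The Sarnak--Xue conjecture holds along the tower $\Gamma(p^n)$ for the cuspidal multiplicity of every cohomological representation.}

\vskip5pt
So the exponent of Marshall--Shin is valid at inert primes as well, and for lattices defined by division algebras. The proof does not use the classification of automorphic representations. The bound on $\tH_i$ also constrains the non-classical part of completed homology. To our knowledge it is new already for Picard modular surfaces, where it reads $\dim\tH_1\leq3$. We then treat further groups, cf. \ref{thm_orth} and \ref{thm_cox}.

\vskip5pt
\textbf{Theorem 4.} {\it Let $p$ be suitable and $i<d$.
\begin{itemize}
\item[(i)] If $G(\R)$ is the product of $\mathrm{Spin}(d,2)$, $d\geq3$, and a compact group, then $\dim\tH_i\leq f(d+2)i/2$ and $\dim H^i(\Gamma(p^n),V)\ll[\Gamma:\Gamma(p^n)]^{i/(d+1)}$.
\item[(ii)] For every $G$, including the types $E_6$ and $E_7$, one has $\dim\tH_i\leq\dim G-h-(d-i)$.
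\end{itemize}}

\vskip5pt
The method has limits. It applies to $p$-power levels and says nothing about $p$-torsion. Apart from Theorem 1, it excludes the finitely many unsuitable primes. In higher rank it bounds Betti numbers without separating the representations which contribute to a given degree, so we do not claim the Sarnak--Xue conjecture there. We prove no lower bounds.

\vskip7pt
\textbf{Notation}: We write $C$ for the completion of $\overline{\Q}_p$, $k=\overline{\F}_p$ and $\nu=\dim G$. Modules over Iwasawa and distribution algebras are right modules. Constants implied by $\ll$ do not depend on $n$.

\section{Reminder on Iwasawa modules and completed cohomology}\label{sec_reminder}

In this section we fix notation and state the results that we quote.

\subsection{Some algebraic background}

\subsubsection{Lie algebras}
Let $\fg_{\Q_p}$ be the Lie algebra of $G_{\Q_p}$, identified with its dual by the Killing form $\langle\,,\rangle$. If $p$ is suitable, we fix a semisimple $\Z_p$-model $\mathcal G$ of $G$, with Lie algebra $\fg$. The Killing form is then perfect on $\fg$. Let $\varphi$ be the Frobenius endomorphism of the variety $\fg_k$, relative to its $\F_p$-structure. It has zero differential and preserves the dimension of adjoint orbits.

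Let $\ft\subset\fg_k$ be a Cartan subalgebra, with positive roots $\Phi^+$ and Weyl group $W$. As $p>h$, the prime $p$ is very good and does not divide $|W|$. We use the following facts, for which we refer to \cite{Ja}.
\begin{itemize}
\item[(L1)] The ring of invariant polynomials on $\fg_k$ is isomorphic to $k[\ft]^W$. It is freely generated by homogeneous polynomials $P_a$ defined over $\F_p$, with $|\Phi^+|+\sum_a\deg P_a=\nu$. Their common zeros are the nilpotent elements, which form finitely many orbits.
\item[(L2)] Orbit maps are smooth. So an orbit has tangent space $[\fg_k,\zeta]$ at $\zeta$, with the symplectic form $\omega_\zeta([x,\zeta],[y,\zeta])=\langle\zeta,[x,y]\rangle$.
\item[(L3)] The centralizer of a nilpotent element $\zeta$ lies in a parabolic subgroup whose Lie algebra is orthogonal to $\zeta$.
\item[(L4)] If $\mathcal B_\zeta$ is the variety of Borel subalgebras containing $\zeta$, then $\frac12\dim(G\cdot\zeta)\leq|\Phi^+|-\dim\mathcal B_\zeta$.
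\end{itemize}

\begin{definition}\label{def_delta}
Let $\Omega\supset k$ be algebraically closed and $\zeta\in\fg_\Omega$. Choose $\lambda\in\ft_\Omega$ conjugate to the semisimple part of $\zeta$. Let $\fz\subset\ft$ be the intersection of the kernels of the roots vanishing on $\lambda$, and let $W_\fz\subset W$ be the setwise stabilizer of $\fz$. We define $e(\zeta)$ as the minimum of $\sum_b\deg Q_b$, over all families of homogeneous polynomials $Q_b\in k[\fz]^{W_\fz}$ whose only common zero is $0$. We put $\delta(\zeta)=\frac12\dim(G\cdot\zeta)+e(\zeta)$.
\end{definition}

The function $\delta$ is constant on the members of a finite partition of $\fg_k$ into constructible sets. So its maximum on a closed subvariety of $\fg_k$ does not depend on $\Omega$. Moreover, $\delta(\zeta)$ is at most the sum of the values of $\delta$ on the components of $\zeta$ in the simple factors.

\subsubsection{Iwasawa algebras}
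Let $K\subset G(\Q_p)$ be compact open and $\Lambda=\Lambda(K)=\Z_p[[K]]$. The \emph{dimension} of a finitely generated $\Lambda[1/p]$-module $M$ is $\nu$ minus its grade, which is the least $j$ with $\mathrm{Ext}^j(M,\Lambda[1/p])\neq0$. The ring $\Lambda(K)$ is a crossed product over $\Lambda(K')$ for any open normal subgroup $K'$. Hence restriction to an open subgroup and induction from it preserve the dimension \cite[Prop. 3.2]{SV}.

For suitable $p$, let $K_n$ be the kernel of $\mathcal G(\Z_p)\to\mathcal G(\Z/p^n)$, and put $\Gamma(p^n)=\Gamma\cap K_n$. Suppose that $K=K_{n_0}$ with $n_0\geq1$. This is a uniform group. Choose a basis $x_1,\dots,x_\nu$ of $\fg$ and put $b_a=\exp(p^{n_0}x_a)-1\in\Lambda$. The graded ring of $\Lambda/p$ for the filtration by powers of its maximal ideal is
$$S=\F_p[b_1,\dots,b_\nu]\cong\Sym(\fg/p),\qquad b_a\mapsto x_a.$$
Write $M=M^\circ[1/p]$ with $M^\circ$ finitely generated over $\Lambda$ and $p$-torsion free. The support of the $S$-module $\gr(M^\circ/p)$ is a closed cone $\Ch(M^\circ)\subset\fg_k$, and
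\begin{equation}\label{eq_dim}
\dim M=\dim\Ch(M^\circ),
\end{equation}
see \cite[\S3]{AW} or \cite[\S3]{DPS}.

For rational $t$ with $0<t<1$, let $D_t$ be the completion of $\Lambda[1/p]$ for
$$v_t\Big(\sum_\alpha c_\alpha b^\alpha\Big)=\min_\alpha\big(v_p(c_\alpha)+t|\alpha|\big).$$
By \cite[Thm. 4.5]{ST}, $v_t$ is a valuation, $D_t$ is noetherian, and $\gr D_t=S[\epsilon^{\pm1}]$, where $\epsilon$ is the symbol of $p$. The inverse limit of the $D_t$ is the distribution algebra $D(K)$. It contains $U(\fg_{\Q_p})$, with $p^{n_0}x_a=\log(1+b_a)$. If $\Pi$ is the admissible Banach representation dual to $M$, then the dual of its space $\Pi^{\la}$ of locally analytic vectors is $M^\circ\otimes_\Lambda D(K)$ \cite[Thm. 7.1]{ST}.

\subsection{Completed cohomology and the flag variety}\label{subsec_CC}

The closure $K$ of $\Gamma$ in $G(\Q_p)$ is open, by strong approximation. We have
$$\tH_i=H_i(\Gamma,\Lambda)[1/p],$$
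and its dual is the completed cohomology $\Pi^i=H^i(\Gamma,\mathcal C(K,\Q_p))$, where $\mathcal C$ denotes continuous functions.

Let $\Gamma'\subset\Gamma$ be a congruence subgroup. By transfer, $\tH_i$ is a direct summand of the module induced from the completed homology of $\Gamma'$. Also, two-sided ideals of $U(\fg_{\Q_p})$ are stable under $K$. So it suffices to prove each of our assertions for $\Gamma'$, and we shrink $\Gamma$ freely. In particular we assume that $\Gamma$ is torsion free, and that $K=K_{n_0}$ when $p$ is suitable.

Each isomorphism $\iota:\mathbb C\cong C$ turns the Hodge cocharacter into a conjugacy class of cocharacters of $G^{\mathrm{ad}}_C$. We let $\cP=\cP^\iota$ be the associated flag variety, normalized as the target of the Hodge--Tate period map. For $x\in\cP$, let $\fp_x$ be its parabolic subalgebra and $\fn_x=\fp_x^\perp$. The $\fn_x$ form a subbundle $\fn^0\subset\cO_\cP\otimes\fg_C$. We put
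$$\cP_\zeta=\{x\in\cP:\zeta\in\fp_x\},\qquad\Sigma_i=\{\zeta:\dim\cP^\iota_\zeta\geq d-i\text{ for all }\iota\}.$$
By semicontinuity, $\Sigma_i$ is closed. If $p$ is suitable, the $\cP^\iota$ have smooth projective models over the ring of integers of an unramified extension of $\Q_p$. The same formula then defines a closed subset of the affine space $\fg$ over that ring, and we set
$$\delta_i=\max\{\delta(\zeta):\zeta\in\Sigma_i(k)\}.$$
Note that $\delta_i$ is nondecreasing in $i$.

\begin{theorem}[Rodr\'iguez Camargo, Lan--Pan]\label{thm_input}
Fix $\iota$, let $\Gamma$ be sufficiently small, and let $\mathcal L$ be the anticanonical bundle of $\cP$. There are a topological space $\cS$, a continuous map $\pi_{\mathrm{HT}}:\cS\to\cP$, and a sheaf $\cO^{\la}$ of $\pi_{\mathrm{HT}}^{-1}\cO_\cP$-modules with a $C$-linear action of $\fg_C$, such that:
\begin{itemize}
\item[(i)] the action satisfies the Leibniz rule with respect to $\cO_\cP$, and $\fn^0$ acts by zero;
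\item[(ii)] $H^i(\cS,\cO^{\la})$ contains $\Pi^{i,\la}\otimes_{\Q_p}C$ as a $\fg_C$-submodule;
\item[(iii)] $H^i(\cS,\mathcal L^{-c}\otimes_{\cO_\cP}\cO^{\la})=0$ for all $i<d$ and $c\geq1$.
\end{itemize}
\end{theorem}

\begin{proof}
We first pass to a Shimura datum. Let $Z(G)$ be the centre of $G$. Choose a maximal $\Q$-torus $T\subset G$ such that some point of $X$, viewed as a homomorphism into $G^{\mathrm{ad}}_\R$, factors through $T/Z(G)$. The group $T(\R)$ is compact. Put $G_1=(G\times T)/Z(G)$. Its maximal torus $(T\times T)/Z(G)$ is isomorphic to $T\times T/Z(G)$. So the chosen point lifts to $G_1$ and defines a Shimura datum with derived group $G$.

Take a small neat level $K_1^p\cdot(K\times K_T)$, with $K_T\subset T(\Q_p)$. Arithmetic subgroups of $G_1/G$ are finite. Hence the identity component of the Shimura variety is $\Gamma\backslash X$ for an arbitrarily small congruence subgroup $\Gamma\subset G(\Q)$. The completed cohomology of tame level $K_1^p$ has the direct factor $H^i(\Gamma,\mathcal C(K\times K_T,\Q_p))$. This contains $\Pi^i$ as a direct summand, on which $K_T$ acts trivially.

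Let $\cS$ be the space underlying the toroidal compactification at infinite level. Let $\cO^{\la}$ be its sheaf of locally analytic functions and $\pi_{\mathrm{HT}}$ the Hodge--Tate period map. Then (i) and (ii) follow from \cite[Thms. 1.1.8, 1.1.9]{RC}.

Finally, \cite[Thm. 4.3.4]{LP} (see also \cite[\S2.1]{Pan}) gives vanishing in degrees below $d$ after twisting $\cO^{\la}$ by the inverse of an equivariant line bundle. Its hypothesis is that a positive power of the corresponding automorphic line bundle extends to an ample bundle on the minimal compactification. The bundle $\mathcal L$ corresponds to the canonical bundle of the Shimura variety \cite[Thm. 1.1.4]{RC}. So the hypothesis holds for $\mathcal L^c$ by the theorem of Baily--Borel, and (iii) follows.
\end{proof}

\section{Crossed products and characteristic varieties}\label{sec_local}

In this section, $p$ is suitable, $K=K_{n_0}$, and $M^\circ$ is a finitely generated $p$-torsion free $\Lambda$-module. We put $M_t=M^\circ\otimes_\Lambda D_t$. The first lemma is close to the proof of \cite[Thm. 4.11]{ST} and to results of \cite{So}.

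\begin{lemma}\label{lem_gr}
For all sufficiently small $t$, the $D_t$-module $M_t$ has a filtration with
$$\gr M_t\cong\gr(M^\circ/p)\otimes_{\F_p}\F_p[\epsilon^{\pm1}].$$
\end{lemma}

\begin{proof}
Write $M^\circ=\Lambda^s/R$, and give $M_t$ the quotient filtration from $D_t^s$. Since $M^\circ$ has no $p$-torsion, $R/p$ embeds in $(\Lambda/p)^s$. Choose finitely many $r_l\in R$ whose reductions have symbols $\sigma_l$ generating $\gr(R/p)\subset S^s$. Let $d_l=\deg\sigma_l$, and take $t$ so small that $td_l<1$ for all $l$. Then $v_t(r_l)=td_l$, and the symbol of $r_l$ in $(\gr D_t)^s$ is again $\sigma_l$.

Let $r\in R$ with $v_t(r)\geq\gamma$. Its reduction has order at least $\gamma/t$. By completeness of $\Lambda/p$, we may write $\bar r=\sum_l\bar r_l\bar\lambda_l$ with $\bar\lambda_l$ of order at least $\gamma/t-d_l$. Lift the $\bar\lambda_l$ coefficient by coefficient, lifting $0$ to $0$. We get
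$$r=\sum_lr_l\lambda_l+pr',\qquad v_t(\lambda_l)\geq\gamma-td_l,\quad r'\in R,\quad v_t(r')\geq\gamma-1.$$
Repeating this with $r'$ and passing to the limit gives $r=\sum_lr_l\mu_l$ with $v_t(\mu_l)\geq\gamma-td_l$. Hence the $\sigma_l$ generate $\gr(R[1/p])$ over $S[\epsilon^{\pm1}]$.

The submodule $RD_t\subset D_t^s$ is the closure of $R[1/p]$, so it has the same graded module. The lemma follows.
\end{proof}

We now choose the radius so that two terms of the logarithm have the same size.

\begin{lemma}\label{lem_crit}
Let $n\geq0$, $q=p^n$ and $t=\frac1{q(p-1)}$. Let $U_t$ be the closure of $U(\fg_{\Q_p})$ in $D_t$.
\begin{itemize}
\item[(i)] The element $X_a=p^{n+n_0}x_a$ has valuation $\frac1{p-1}$ and symbol $y_a=b_a^q+\epsilon^{-1}b_a^{pq}$.
\item[(ii)] One has $\gr U_t=\F_p[\epsilon^{\pm1}][y_1,\dots,y_\nu]$, and $D_t$ is a crossed product of $K/K^{pq}$ over $U_t$.
\end{itemize}
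\end{lemma}

\begin{proof}
We have $X_a=q\sum_{c\geq1}(-1)^{c-1}b_a^c/c$, and the $c$-th term has valuation $n+tc-v_p(c)$. The minimum of this is $\frac1{p-1}$, attained exactly at $c=q$ and $c=pq$. As $p$ is odd, this gives (i).

The ring $S[\epsilon^{\pm1}]$ is free over the polynomial ring $\F_p[\epsilon^{\pm1}][y_1,\dots,y_\nu]$, on the monomials $b^\alpha$ with all $\alpha_a<pq$. This identifies $\gr U_t$. By completeness, $D_t$ is free over $U_t$ on the same monomials. It is therefore also free on the products $\prod_a(1+b_a)^{\alpha_a}$ with all $\alpha_a<pq$, which represent $K/K^{pq}$. Finally, $K$ normalizes $U_t$, and the generators $\exp(pX_a)$ of $K^{pq}$ lie in $U_t$.
\end{proof}

\begin{pro}\label{pro_pencil}
Let $I\subset U(\fg_{\Q_p})$ be an ideal annihilating $M^\circ\otimes_\Lambda D(K)$. Let $\cV$ be the flat closed $\Z_p$-subscheme of $\fg$ defined by $\gr I\cap\Sym\fg$, where $\gr I$ is taken for the degree filtration. Then
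$$\xi+u\varphi(\xi)\in\cV(k)\qquad\text{for all }\xi\in\Ch(M^\circ)(k)\text{ and }u\in k.$$
\end{pro}

\begin{proof}
Let $P\in\gr I\cap\Sym\fg$ be homogeneous of degree $c$, with nonzero reduction $\bar P$. Choose $z\in I$ with leading term $P$, and let $t$ be as in Lemma \ref{lem_crit}. In terms of ordered monomials,
$$p^{c(n+n_0)}z=P(X_1,\dots,X_\nu)+\sum_{l<c}p^{(c-l)(n+n_0)}P^{(l)}(X_1,\dots,X_\nu),$$
with $P^{(l)}$ independent of $n$. So for large $n$, the symbol of this element is $\bar P(y_1,\dots,y_\nu)$.

The image of $M^\circ\otimes_\Lambda D(K)$ is dense in $M_t$, so $z$ annihilates $M_t$. Restrict $M_t$ to $U_t$. For large $n$, Lemmas \ref{lem_gr} and \ref{lem_crit} show that the support of $\gr M_t$ over $\gr U_t$ is the image of $\Ch(M^\circ)\times\mathbb G_m$ under the finite map
$$(\xi,\epsilon)\longmapsto\big(\varphi^n(\xi)+\epsilon^{-1}\varphi^{n+1}(\xi),\,\epsilon\big).$$
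The polynomial $\bar P$ vanishes on this support. It has coefficients in $\F_p$, so
$$\bar P\big(\xi+u\varphi(\xi)\big)^q=\bar P\big(\varphi^n(\xi)+u^q\varphi^{n+1}(\xi)\big)=0$$
for all $u\neq0$, and hence for all $u$. The polynomials $\bar P$ define the special fibre of $\cV$.
\end{proof}

\section{Annihilators of completed cohomology}\label{sec_global}

In this section $p$ is arbitrary. We fix $\iota$ and work over $C$.

Let $\cD$ be the quotient of the smash product $\cO_\cP\otimes U(\fg_C)$ by the ideal generated by $\fn^0$. By Theorem \ref{thm_input}(i), $\cO^{\la}$ is a module over $\pi_{\mathrm{HT}}^{-1}\cD$. The degree filtration on $U(\fg_C)$ induces a filtration $F_\bullet\cD$. Its graded sheaf is a quotient of the sheaf of functions on
$$\widetilde\fg=\{(x,\zeta)\in\cP\times\fg_C:\zeta\in\fp_x\}.$$
The projection $\mu:\widetilde\fg\to\fg_C$ is proper, with fibres $\cP_\zeta$.

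\begin{lemma}\label{lem_support}
Let $\cF$ be a vector bundle on $\cP$ and $j\geq1$. The right $U(\fg_C)$-module $\mathcal H=H^j(\cP,\cF\otimes_{\cO_\cP}\cD)$ is finitely generated. Its associated variety lies in $\{\zeta:\dim\cP_\zeta\geq j\}$.
\end{lemma}

\begin{proof}
Filter $\mathcal H$ by the images of the groups $H^j(\cP,\cF\otimes F_c\cD)$. This filtration is exhaustive and bounded below. Its graded module is a subquotient of $H^j(\cP,\cF\otimes\gr\cD)$ over $\Sym\fg_C$. The latter is the module of global sections of $R^j\mu_*$ of a coherent sheaf on $\widetilde\fg$. It is finitely generated because $\mu$ is proper. By the theorem on formal functions, it vanishes where the fibres of $\mu$ have dimension less than $j$.
\end{proof}

\begin{theorem}\label{thm_ann}
Let $i<d$, and let $I_i\subset U(\fg_{\Q_p})$ be the annihilator of $\Pi^{i,\la}$. The zero locus of $\gr I_i$ in $\fg_C$ is contained in $\Sigma_i$.
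\end{theorem}

\begin{proof}
Put $j=d-i$. Since $\mathcal L$ is ample, there is an exact sequence of vector bundles
$$0\to\cF\to\mathcal E_j\to\cdots\to\mathcal E_1\to\cO_\cP\to0$$
in which each $\mathcal E_a$ is a direct sum of negative powers of $\mathcal L$. Let $\gamma\in H^j(\cP,\cF)$ be its class.

The sequence stays exact after tensoring with $\cO^{\la}$. By Theorem \ref{thm_input}(iii), we have $H^{i+a-1}(\cS,\mathcal E_a\otimes\cO^{\la})=0$ for $1\leq a\leq j$. So the composite of the connecting maps
$$H^i(\cS,\cO^{\la})\longrightarrow H^d(\cS,\cF\otimes\cO^{\la})$$
is injective. Up to sign, it is the cup product with $\gamma$.

The action of $\cD$ on $\cO^{\la}$ gives a cup product
$$\mathcal H\times H^i(\cS,\cO^{\la})\longrightarrow H^d(\cS,\cF\otimes\cO^{\la}),\qquad\mathcal H=H^j(\cP,\cF\otimes\cD).$$
It satisfies $(\beta z)\cup v=\beta\cup(zv)$ for $z\in U(\fg_C)$, because the pairing of sheaves does. Let $\tilde\gamma\in\mathcal H$ be the image of $\gamma$, and let $J$ be its annihilator, a right ideal of $U(\fg_C)$. For $z\in J$ we obtain
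$$\gamma\cup(zv)=(\tilde\gamma z)\cup v=0,$$
and therefore $zv=0$. By Theorem \ref{thm_input}(ii), $J$ annihilates $\Pi^{i,\la}\otimes C$, whose annihilator is $I_i\otimes C$.

Thus $U(\fg_C)/(I_i\otimes C)$ is a quotient of the submodule $U(\fg_C)/J$ of $\mathcal H$. By Lemma \ref{lem_support}, every zero $\zeta$ of $\gr I_i$ satisfies $\dim\cP^\iota_\zeta\geq j$. The ideal $I_i$ does not depend on $\iota$, so this holds for every $\iota$.
\end{proof}

\section{Frobenius pencils and the dimension of completed homology}\label{sec_dim}

From now on $p$ is suitable. In the first two subsections all varieties are over $k$, and $G$ also denotes $\mathcal G_k$. We call $u\mapsto\xi+u\varphi(\xi)$ the \emph{pencil} of $\xi\in\fg_k$.

\subsection{Nilpotent pencils}

Let $\mathcal Q$ be a variety of parabolic subgroups of $G$. Its tangent space at $x$ is $\fg_k/\fp_x$, which pairs with $\fp_x^\perp$.

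\begin{lemma}\label{lem_liouville}
Let $Y$ be a smooth irreducible variety and $\bO$ an adjoint orbit. Let $\alpha:Y\to\bO$ and $\psi:Y\to\mathcal Q$ be morphisms with $\alpha(y)\in\fp_{\psi(y)}^\perp$ for all $y$. Then the one-form $\theta=\langle\alpha,d\psi\rangle$ on $Y$ satisfies $d\theta=-\alpha^*\omega$.
\end{lemma}

\begin{proof}
The assertion can be checked on an \'etale $Y$-scheme with dense image. By (L2), we may thus assume that $\alpha=g\cdot\eta$, for a fixed $\eta\in\bO$ and a morphism $g:Y\to G$. Write $\psi=g\cdot\psi'$. Then $\eta\in\fp_{\psi'(y)}^\perp$ for all $y$, and
$$\theta=\langle\eta,g^{-1}dg\rangle+\langle\eta,d\psi'\rangle.$$

Let $P_0$ be the stabilizer of some point in the image of $\psi'$. Its Lie algebra $\fp_0$ is orthogonal to $\eta$. The group $P_0$ has finitely many orbits on $\mathcal Q$. Their tangent spaces are the images of $\fp_0$, since intersections of two parabolic subgroups are smooth. A dense open subset of $Y$ is mapped by $\psi'$ into one such orbit. Hence $\langle\eta,d\psi'\rangle=0$.

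The Maurer--Cartan equation now gives $d\theta=d\langle\eta,g^{-1}dg\rangle=-\alpha^*\omega$.
\end{proof}

\begin{pro}\label{pro_nilp}
Let $Y\subset\fg_k$ be an irreducible subvariety such that $\xi+u\varphi(\xi)$ is nilpotent for all $\xi\in Y$ and $u\in k$. Let $\bO$ be the orbit containing this element for general $(\xi,u)$. Then $\dim Y\leq\frac12\dim\bO$.
\end{pro}

\begin{proof}
We shrink $Y$ so that it is smooth and lies in a single orbit. Then $\varphi(Y)$ lies in a single orbit too. After shrinking again, there is a $u\in k^\times$ with $\xi+u\varphi(\xi)\in\bO$ for all $\xi\in Y$.

By (L2) and (L3), there is an equivariant morphism from $\bO$ to some $\mathcal Q$, such that each element of $\bO$ is orthogonal to the parabolic subalgebra of its image. Composing it with the pencils gives a rational map $\psi$ from $Y\times\mathbb P^1$ to $\mathcal Q$. Its indeterminacy locus has codimension at least two, so it does not dominate $Y$. We may therefore assume that $\psi$ is a morphism. By continuity,
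$$u_0\xi+u_1\varphi(\xi)\in\fp_{\psi(\xi,[u_0:u_1])}^\perp\qquad\text{for all }\xi\in Y,\ [u_0:u_1]\in\mathbb P^1.$$

For $v\in T_\xi Y$, the derivative $d\psi(v)$ is a section of the pull-back of the tangent bundle of $\mathcal Q$ to $\{\xi\}\times\mathbb P^1$. Hence
$$\theta_{(u_0,u_1)}(v)=\big\langle u_0\xi+u_1\varphi(\xi),\,d\psi(v)\big\rangle$$
is a global section of $\cO_{\mathbb P^1}(1)$, that is, a linear form in $(u_0,u_1)$. So we have an identity of one-forms on $Y$,
$$\theta_{(1,u)}=\theta_{(1,0)}+u\,\theta_{(0,1)}.$$

We apply Lemma \ref{lem_liouville} to each of these three forms. As $\varphi$ has zero differential, $d\theta_{(0,1)}=0$, and the differential of $\xi\mapsto\xi+u\varphi(\xi)$ is the identity. Fix $\xi\in Y$ and put $\eta=u\varphi(\xi)$ and $\zeta=\xi+\eta$. We conclude that $T_\xi Y\subset[\fg_k,\xi]\cap[\fg_k,\zeta]$, and that
\begin{equation}\label{eq_forms}
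\omega_\xi(v,v')=\omega_\zeta(v,v')\qquad\text{for all }v,v'\in T_\xi Y.
\end{equation}

Consider the symplectic space $[\fg_k,\xi]\oplus[\fg_k,\eta]\oplus[\fg_k,\zeta]$ with the form $\omega_\xi+\omega_\eta-\omega_\zeta$, and its subspaces
$$A=\{(v,0,v):v\in T_\xi Y\},\qquad B=\{([x,\xi],[x,\eta],[x,\zeta]):x\in\fg_k\}.$$
The space $A$ is isotropic by (\ref{eq_forms}), and $B$ is isotropic because $\xi+\eta-\zeta=0$. They are orthogonal to each other, since
$$\omega_\xi(v,[x,\xi])=-\langle v,x\rangle=\omega_\zeta(v,[x,\zeta]).$$
So $A+B$ is isotropic. Its projection to the middle summand is surjective and kills $A$. Therefore
$$\dim Y+\dim[\fg_k,\eta]\leq\tfrac12\big(\dim[\fg_k,\xi]+\dim[\fg_k,\eta]+\dim\bO\big).$$
Since $\eta$ is a nonzero multiple of $\varphi(\xi)$, we have $\dim[\fg_k,\eta]=\dim[\fg_k,\xi]$. The proposition follows.
\end{proof}

\subsection{Arbitrary pencils}

\begin{pro}\label{pro_general}
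Let $Z\subset\fg_k$ be an irreducible closed cone, with function field $E$ and generic point $\xi\in\fg_E$. Let $u$ be an indeterminate, $\Omega$ an algebraic closure of $E(u)$, and $\zeta=\xi+u\varphi(\xi)\in\fg_\Omega$. Then $\dim Z\leq\delta(\zeta)$.
\end{pro}

\begin{proof}
Let $R\subset k[Z]$ be the subalgebra generated by the coefficients of the polynomials $P_a(\zeta)\in k[Z][u]$. The fibre $Z_0$ of $Z\to\mathrm{Spec}\,R$ through $0$ consists of the points of $Z$ whose pencil is nilpotent. The members of these pencils are specializations of $\zeta$, so their orbits have dimension at most $\dim(G\cdot\zeta)$. Proposition \ref{pro_nilp} gives
$$\dim Z\leq\dim Z_0+\dim R\leq\tfrac12\dim(G\cdot\zeta)+\dim R.$$

It remains to show that $\dim R\leq e(\zeta)$. Take $\lambda$ and $\fz$ as in Definition \ref{def_delta}, and a family of polynomials $Q_b$, of degrees $e_b$, with $\sum_be_b=e(\zeta)$. We have $P_a(\lambda)=P_a(\zeta)$.

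\emph{Step 1: $Q_b(\lambda)\in E(u)$.} Since $p\nmid|W|$, the residue field extensions of $\ft\to\ft/W$ are separable. So $\lambda$ is separable over $E(u)$. An automorphism of $\Omega$ over $E(u)$ sends $\lambda$ to $w\lambda$ for some $w\in W$. It does not change the set of roots vanishing on $\lambda$, so $w\in W_\fz$. Hence it fixes $Q_b(\lambda)$.

\emph{Step 2: $Q_b(\lambda)$ is a polynomial in $u$ of degree at most $e_b$.} The ring $k[\fz]$ is integral over the subring generated by the $P_a|_\fz$. So $Q_b(\lambda)$ is integral over $E[u]$, and lies in $E[u]$. In the same way, $u^{-e_b}Q_b(\lambda)=Q_b(\lambda/u)$ is integral over the ring generated by the elements $P_a(u^{-1}\xi+\varphi(\xi))$. So it lies in $E[u^{-1}]$. Setting $u^{-1}=0$ in the integral equation shows moreover that the coefficient of $u^{e_b}$ in $Q_b(\lambda)$ is integral over the ring generated by the elements $P_a(\varphi(\xi))=P_a(\xi)^p$.

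\emph{Step 3: counting parameters.} Let $E_0\subset E$ be the field generated over $k$ by the coefficients of $u^0,\dots,u^{e_b-1}$ in the $Q_b(\lambda)$. It has transcendence degree at most $e(\zeta)$.

The only common zero of the $Q_b$ is $0$, so $k[\fz]$ is integral over the subring which they generate. Hence each $P_a(\zeta)$ is integral over the ring generated by the $Q_b(\lambda)$. Setting $u=0$, we see that the $P_a(\xi)$ are algebraic over $E_0$. By Step 2, so are the remaining coefficients of the $Q_b(\lambda)$. It follows that the value of $P_a(\zeta)$ at any $u\in k$ is algebraic over $E_0$. By interpolation, so are its coefficients. Thus $R$ is algebraic over $E_0$, and $\dim R\leq e(\zeta)$.
\end{proof}

\subsection{The dimension of completed homology}

\begin{theorem}\label{thm_dim}
For suitable $p$ and $i<d$, one has $\dim\tH_i\leq\delta_i$.
\end{theorem}

\begin{proof}
Write $\tH_i=M^\circ[1/p]$ as in section \ref{sec_reminder}. The ideal $I_i$ annihilates the dual $M^\circ\otimes_\Lambda D(K)$ of $\Pi^{i,\la}$. Let $\cV$ be the associated flat scheme, as in Proposition \ref{pro_pencil}. Its generic fibre is dense in it, and lies in the closed set $\Sigma_i$ by Theorem \ref{thm_ann}. So $\cV(k)\subset\Sigma_i(k)$.

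Let $Z$ be an irreducible component of $\Ch(M^\circ)$. By Proposition \ref{pro_pencil}, the pencils of all points of $Z$ lie in $\Sigma_i$. So the element $\zeta$ of Proposition \ref{pro_general} lies in $\Sigma_i(\Omega)$, and $\dim Z\leq\delta(\zeta)\leq\delta_i$. We conclude by (\ref{eq_dim}).
\end{proof}

\section{Growth of Betti numbers and examples}\label{sec_examples}

\subsection{From dimension to growth}

The passage from completed homology to finite level follows \cite{CE09}. We include a proof of the estimate that we need.

\begin{lemma}\label{lem_growth}
Let $M$ be a nonzero finitely generated $\Lambda[1/p]$-module of dimension $s$. Let $V$ be a finite-dimensional continuous representation of $K$ over $\Q_p$. Then $\dim\Tor_a^{\Lambda(K_n)}(M,V)\ll p^{ns}$ for every $a$.
\end{lemma}

\begin{proof}
Put $q=p^{n-n_0}$. For large $n$, the group $K_n$ acts trivially on the reduction modulo $p$ of a stable lattice in $V$. So the dimension in question is at most $\dim V$ times that of
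$$\Tor_a^{\Lambda(K_n)/p}(M^\circ/p,\F_p)=\Tor_a^{\Lambda/p}\big(M^\circ/p,\F_p[K/K_n]\big).$$
We have $\gr\F_p[K/K_n]=S/(b_1^q,\dots,b_\nu^q)$. By the spectral sequence of a filtered free resolution, it suffices to bound the length of the Koszul homology of $b_1^q,\dots,b_\nu^q$ on $\gr(M^\circ/p)$.

Extend scalars to $k$. A linear change of variables preserves the ideal $(b_1^q,\dots,b_\nu^q)$. So we may assume that $b_1,\dots,b_s$ is a system of parameters for the module. The Koszul complex of $b^q$ is an iterated extension of $q$ copies of that of $b$. Hence the total length for $b_1^q,\dots,b_s^q$ is at most $q^s$ times the finite total length for $b_1,\dots,b_s$. Each of the remaining $\nu-s$ elements at most doubles it.
\end{proof}

\begin{theorem}\label{thm_growth}
Let $p$ be suitable, $i<d$, and $V$ an algebraic representation of $G_{\mathbb C}$. Then
$$\dim H^i(\Gamma(p^n),V)\ll p^{n\delta_i}\asymp[\Gamma:\Gamma(p^n)]^{\delta_i/\nu}.$$
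\end{theorem}

\begin{proof}
The dual of $V$ is defined over a number field. After completing at a place above $p$, it gives a representation $V'$ of $K$ over $\Q_p$, and it suffices to bound $H_i(\Gamma(p^n),V')$. There is a spectral sequence
$$\Tor_a^{\Lambda(K_n)}(\tH_b,V')\Longrightarrow H_{a+b}(\Gamma(p^n),V').$$
For $b\leq i$, Theorem \ref{thm_dim} gives $\dim\tH_b\leq\delta_b\leq\delta_i$. Now apply Lemma \ref{lem_growth}.
\end{proof}

\subsection{Ball quotients}

Suppose that exactly one simple factor of $G_\R$ is noncompact. As $G$ is almost simple over $\Q$, each of the $f$ simple factors of $G_C$ corresponds to the noncompact one for some $\iota$. So an element of $\Sigma_i$ satisfies the condition on the zero locus in every simple factor. This allows us to estimate $\delta$ one factor at a time, here and in the next subsection.

\begin{theorem}\label{thm_ball}
If $G(\R)$ is the product of $\mathrm{SU}(d,1)$ and a compact group, then $\delta_i\leq f(d+1)i$ for all $i<d$.
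\end{theorem}

\begin{proof}
Put $N=d+1$ and $m=N-i\geq2$. Each factor is $\mathfrak{sl}_N$, and the flag variety is the projective space of the standard representation or of its dual. So we must show that $\delta(\zeta)\leq Ni$ whenever $\zeta\in\mathfrak{sl}_N(k)$ has an eigenspace of dimension at least $m$.

The dimension of the centralizer of $\zeta$ in $\mathfrak{gl}_N$ is the sum of the squares of the parts of a partition of $N$, one of which is at least $m$. It is thus at least $m^2+i$, and
$$\tfrac12\dim(G\cdot\zeta)\leq\tfrac12(N^2-m^2-i)=Ni-\tfrac12i(i+1).$$

Let $s_c$ be the number of eigenvalues of algebraic multiplicity $c$. The group $W_\fz$ permutes the eigenvalues of equal multiplicity. For each $c$, take their elementary symmetric functions, of degrees $1,\dots,s_c$. Since the trace vanishes and $p>N$, one of the linear functions can be omitted. So
$$e(\zeta)\leq\sum_c\tfrac12s_c(s_c+1)-1.$$
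Let $c\geq m$ be the algebraic multiplicity of the given eigenvalue. If $s_c=1$, there are at most $i$ other eigenvalues. If $s_c\geq2$, there are at most $N-2m+2\leq i$ eigenvalues in all. In both cases $e(\zeta)\leq\frac12i(i+1)$, which gives $\delta(\zeta)\leq Ni$.
\end{proof}

Since $\nu=fd(d+2)$, Theorems \ref{thm_dim} and \ref{thm_growth} now yield the two bounds of Theorem 3.

\begin{coro}\label{cor_SX}
Let $G$ be as in Theorem \ref{thm_ball} and $p$ suitable. Let $\pi$ be an irreducible unitary representation of $G(\R)$ having nonzero relative Lie algebra cohomology with coefficients in some algebraic representation $V$. Its multiplicity in the cuspidal spectrum satisfies
$$m(\pi,\Gamma(p^n))\ll[\Gamma:\Gamma(p^n)]^{2/r(\pi)}.$$
\end{coro}

\begin{proof}
Let $i\leq d$ be the lowest degree in which $\pi$ has cohomology. Matsushima's formula \cite[Ch. VII]{BW}, or \cite{Bo} in the noncompact case, gives
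$$m(\pi,\Gamma(p^n))\leq\dim H^i(\Gamma(p^n),V).$$
By the classification of the cohomological representations of $\mathrm{SU}(d,1)$, one has $2/r(\pi)=i/d$; see \cite[Ch. VI]{BW} and the introduction of \cite{MS}. For $i<d$, it remains to note that $\frac{(d+1)i}{d(d+2)}\leq\frac id$. For $i=d$, the claim is the trivial bound for the Betti numbers of coverings of a finite complex.
\end{proof}

\subsection{Orthogonal Shimura varieties}

\begin{theorem}\label{thm_orth}
If $G(\R)$ is the product of $\mathrm{Spin}(d,2)$, $d\geq3$, and a compact group, then $\delta_i\leq f(d+2)i/2$ for all $i<d$.
\end{theorem}

\begin{proof}
Put $N=d+2$, $\ell=\lfloor N/2\rfloor$ and $m=d-i+1\geq2$. Each factor is $\mathfrak{so}_N$, and $\cP_\zeta$ is the variety of isotropic eigenlines of $\zeta$. Eigenspaces for nonzero eigenvalues are totally isotropic. So if $\dim\cP_\zeta\geq d-i$, then either $\zeta$ has rank at most $i$, or it acts by a scalar on a totally isotropic subspace of dimension $m$. We show that $\delta(\zeta)\leq Ni/2$ in both cases.

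Up to sign, the nonzero restrictions to $\fz$ of the $\ell$ standard coordinates of $\ft$ form a system of $s=\dim\fz$ coordinates. The group $W_\fz$ permutes them up to sign. The elementary symmetric functions of their squares show that $e(\zeta)\leq s(s+1)$.

Suppose first that $\zeta$ has rank $2c\leq i$. Its kernel has dimension at least $3$, and $s\leq c$. The elements of rank at most $2c$ form an irreducible variety. Its general member has as connected centralizer the product of $\mathrm{SO}_{N-2c}$ and a torus of rank $c$. So $\frac12\dim(G\cdot\zeta)\leq c(N-c-1)$, and $\delta(\zeta)\leq cN\leq Ni/2$.

In the second case $m\leq\ell$. The elements acting by a scalar on the given subspace form a vector space. Its general member has as connected centralizer the product of $\mathrm{GL}_m$ and a torus of rank $\ell-m$. So, with $\Phi^+$ now the positive roots of $\mathfrak{so}_N$,
$$\tfrac12\dim(G\cdot\zeta)\leq|\Phi^+|-\tfrac12m(m-1).$$
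At least $m$ of the standard coordinates agree up to sign on $\fz$, so $s\leq\ell-m+1$. If equality holds, then one coordinate of $\fz$ occurs $m$ times and the others occur once. The square of the first is then itself $W_\fz$-invariant. In all cases,
$$e(\zeta)\leq2+(\ell-m)(\ell-m+1).$$
We subtract the sum of these two bounds from $Ni/2=N(N-m-1)/2$. The difference is
$$m\big(\ell-\tfrac m2\big)-2\quad\text{if }N=2\ell+1,\qquad(m-1)\big(\ell-\tfrac m2\big)-2\quad\text{if }N=2\ell.$$
Both numbers are nonnegative, since $2\leq m\leq\ell$, and since $\ell\geq3$ when $N$ is even.
\end{proof}

Here $\nu=f(d+2)(d+1)/2$, so Theorem 4(i) follows.

\subsection{A bound for all Shimura varieties}

\begin{theorem}\label{thm_cox}
For every $G$ and every $i<d$, one has $\delta_i\leq\nu-h-(d-i)$.
\end{theorem}

\begin{proof}
Let $\zeta\in\Sigma_i(k)$. The map $\mathcal B_\zeta\to\cP_\zeta$ is surjective, so (L4) gives
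$$\tfrac12\dim(G\cdot\zeta)\leq|\Phi^+|-(d-i).$$
By (L1), it now suffices to show that $e(\zeta)\leq\sum_a\deg P_a-h$.

As $\mathcal B_\zeta$ is infinite, $\fz$ lies in the kernel of a root $\alpha$. Choose basic invariants for each simple factor, and omit the one of degree $h$ in the factor containing $\alpha$. We claim that the others have no common zero $x\neq0$ on $\ker\alpha$.

Such an $x$ lies in the factor containing $\alpha$, to which we restrict. Let $\rho\in k$ be a primitive $h$-th root of unity. Then $x$ and $\rho x$ have the same invariants, so $wx=\rho x$ for some $w\in W$. The group generated by $w$ and the reflection $s_\alpha$ acts on the line $kx$ by a character. As $p\nmid|W|$, the Teichm\"uller lift of this character occurs in the reflection representation in characteristic zero. This produces an eigenvector of $w$ which is fixed by $s_\alpha$ and whose eigenvalue is a primitive $h$-th root of unity. But such eigenvectors are regular \cite{Ko,Sp}. This contradiction proves the claim, and with it Theorem 4(ii).
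\end{proof}

\end{document}
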